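\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Co}{\mathsf C}
\newcommand{\Si}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Logarithmic stability in optimal time for the determination of a potential in the wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a potential $q$ in the wave equation on a complete Riemannian manifold, from waves emitted and recorded in an arbitrary open set during a finite time. We prove a stability estimate with a single logarithm on every compact subset of the region that these waves can explore. Nothing is assumed about the geodesics. The estimate extends to the Dirichlet to Neumann map of a compact manifold, a half space or an infinite wave guide, for arbitrarily short times. An example shows that a power of the logarithm is the best possible modulus. The proof combines geometric optics solutions having a free transverse profile with a unique continuation estimate whose cost exponent grows only polynomially near the light cone.
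\end{abstract}

\section*{Introduction}

Let $(\M,g)$ be a smooth, connected, complete Riemannian manifold without boundary, of dimension $n\geq2$. We write $d$ for its distance, $B(p,r)$ for its open balls and $\Delta$ for its Laplacian. Fix $T>0$. For a real valued $q\in L^\infty(\M)$, let $u_q^F$ be the solution of
\begin{equation}\label{eq}
\left\{\begin{array}{ll}\partial_t^2u-\Delta u+q(x)u=F,&\text{in }(0,2T)\times\M,\\ u(0,\cdot)=\partial_tu(0,\cdot)=0,&\text{in }\M.\end{array}\right.
\end{equation}
Given a non-empty open set $\Oo\subset\M$, the measurements are described by the bounded operator
\[L_q:L^2((0,2T)\times\Oo)\to L^2((0,2T)\times\Oo),\qquad F\mapsto u_q^F|_{(0,2T)\times\Oo}.\]
By finite speed of propagation, $L_q$ depends only on the restriction of $q$ to
\[\M^T=\{x\in\M:\ d(x,\Oo)<T\}.\]
The boundary control method shows that $L_q$ determines this restriction. We are interested in the modulus of continuity of this determination. Set
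\[\Theta(\epsilon)=\frac1{\log(2+1/\epsilon)},\qquad \Theta(0)=0.\]
For $0<\alpha<1$, let $\mathcal C_b^\alpha$ be the space of bounded, uniformly $\alpha$-H\"older functions. All potentials below are real valued. Here is the main result.

\begin{theorem}\label{t1}
Let $M>0$ and let $K\subset\M^T$ be compact. There are $C,\theta>0$ such that, whenever $\norm{q_j}_{L^\infty(\M)}\leq M$, $j=1,2$,
\begin{equation}\label{t1a}
\abs{\int_\M(q_1-q_2)\psi\,dV}\leq C\,\Theta\big(\norm{L_{q_1}-L_{q_2}}\big)^\theta\norm\psi_{H^2}
\end{equation}
for all smooth $\psi$ supported in $K$. If moreover $\norm{q_j}_{\mathcal C^\alpha_b(\M)}\leq M$, then, with other constants $C,\theta>0$,
\begin{equation}\label{t1b}
\norm{q_1-q_2}_{L^\infty(K)}\leq C\,\Theta\big(\norm{L_{q_1}-L_{q_2}}\big)^\theta .
\end{equation}
The constants depend only on $(\M,g)$, $\Oo$, $T$, $K$, $M$ and, in \eqref{t1b}, $\alpha$.
\end{theorem}

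Trapped geodesics and conjugate points are allowed, and $\Oo$ may be as small as we like. When $\M$ is compact and $T>\max_xd(x,\Oo)$, we can take $K=\M$. The proof rests on the following quantitative unique continuation estimate.

\begin{theorem}\label{t2}
Let $p\in\M$ and $r,\tau,M>0$. There are $C,N,\delta^*>0$ with the following property. If $\norm q_{L^\infty(\M)}\leq M$ and $u\in\mathcal C(\R;H^1(\M))\cap\mathcal C^1(\R;L^2(\M))$ solves $\partial_t^2u-\Delta u+qu=0$, then for $0<\delta<\delta^*$
\begin{equation}\label{t2a}
\norm{u(0)}_{L^2(B(p,r+\tau-\delta))}\leq e^{\delta^{-N}}\norm u_{L^2((-\tau,\tau)\times B(p,r))}+C\delta\norm{u(0)}_{H^1(\M)}.
\end{equation}
Consequently, if $\norm{u(0)}_{H^1(\M)}\leq1$, we have on the full ball of uniqueness
\begin{equation}\label{t2b}
\norm{u(0)}_{L^2(B(p,r+\tau))}\leq C\,\Theta\big(\norm u_{L^2((-\tau,\tau)\times B(p,r))}\big)^{\frac1{(n+1)N}}.
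\end{equation}
\end{theorem}

We turn to boundary measurements. Let $\Omega\subset\M$ be a smooth domain of one of two kinds:
\begin{itemize}
\item[(a)] $\overline\Omega$ is a compact submanifold with non-empty boundary $\partial\Omega$;
\item[(b)] $\M=\R^n$, and $\Omega$ is a half space or a wave guide $\omega\times\R$, with $\omega\subset\R^{n-1}$ smooth and bounded.
\end{itemize}
Every compact connected Riemannian manifold with boundary arises as in (a). Put $\Sigma=(0,2T)\times\partial\Omega$. Let $f\in H^1(\Sigma)$ have bounded support and vanish at $t=0$. The solution of $\partial_t^2u-\Delta u+qu=0$ in $(0,2T)\times\Omega$, with zero initial data and $u|_\Sigma=f$, satisfies $\Lambda_qf:=\partial_\nu u\in L^2(\Sigma)$; see \cite{LLT}. We measure this Dirichlet to Neumann map in the norm from $H^1(\Sigma)$ to $L^2(\Sigma)$.

\begin{theorem}\label{t3}
Let $0<T'<T$, $M>0$, $0<\alpha<1$, and let $\Omega^{T'}=\{x\in\Omega:d(x,\partial\Omega)\leq T'\}$. There are $C,\theta>0$ such that, whenever $\norm{q_j}_{\mathcal C_b^\alpha(\overline\Omega)}\leq M$,
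\[\norm{q_1-q_2}_{L^\infty(\Omega^{T'})}\leq C\,\Theta\big(\norm{\Lambda_{q_1}-\Lambda_{q_2}}\big)^\theta.\]
\end{theorem}

In case (b) the potentials need not decay. Our last result shows that only the value of $\theta$ in \eqref{t1b} can be improved.

\begin{theorem}\label{t4}
Let $\M=\R_z\times(\R/2\pi\mathbb Z)^{n-1}$ be the flat cylinder, $\Oo=\{z<0\}$, $T>2$ and $K=\{1\leq z\leq2\}$. For any $M>0$ and $0<\alpha<1$, estimate \eqref{t1b} fails for every $\theta>4\alpha$.
\end{theorem}

Let us recall what was known. Uniqueness from the full Dirichlet to Neumann map in a Euclidean domain is due to Rakesh and Symes \cite{RS}. For general geometries and optimal times, uniqueness follows from the boundary control method of Belishev \cite{B1} and Belishev and Kurylev \cite{BK}, together with Tataru's theorem \cite{Ta}. Interior sources are treated in \cite{HLOS}. H\"older stability has been obtained when enough rays cross the medium; see for instance \cite{SU,BD,SUV,AG}. Kian \cite{Ki} proved it in the wave guide $\omega\times\R$, for non-decaying potentials, when the observation time exceeds the diameter of $\omega$. Bellassoued, Choulli and Yamamoto \cite{BCY} proved a logarithmic estimate from Neumann data on an arbitrary part of the boundary, for long times and for potentials known near the boundary.

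Without such hypotheses, the estimates known to us involve an iterated logarithm. This is the case for the recovery of a manifold from spectral data \cite{BKL2,BILL}. The loss comes from unique continuation. After the work of Robbiano \cite{Ro}, logarithmic versions of Tataru's theorem were proved by Bosi, Kurylev and Lassas \cite{BKL1} and, in optimal form at a fixed distance $\delta$ from the light cone, by Laurent and L\'eautaud \cite{LL}. The boundary control method needs to let $\delta$ tend to $0$, and then the constants blow up. Filippas and Oksanen \cite{FO1,FO2}, whose work is the closest to ours, estimated this blow-up in a Euclidean configuration and obtained a double logarithmic estimate for the potential. Belishev \cite{B2} recently proved that the time-optimal reconstruction of a potential from boundary data is continuous, and left the rate of convergence open.

Theorems \ref{t1} and \ref{t2} remove the second logarithm on every complete manifold. Theorem \ref{t3} gives a rate in Belishev's problem, at every depth $T'<T$, when the data are compared in operator norm. The metric is assumed to be known throughout, and we make no attempt to optimize $\theta$.

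Our geometric optics solutions adapt those of \cite{Ki}. There the wave operator is split into a part which carries the wave and a transverse part which is only a spectator. The geometric optics solutions then have an arbitrary transverse profile, and they read the potential slice by slice. Geodesic polar coordinates give any manifold a similar structure, with spheres as cross sections. This provides waves with a prescribed profile that does not depend on $q$. The proof of Theorem \ref{t2} also uses polar coordinates. We add to the equation a large negative mass which grows with time, and we multiply by the derivative along the radial light rays. The transverse part and the mass then have no flux through the light cone, and an elementary energy estimate follows. In particular, Tataru's theorem is not used.

Several other ingredients are classical. Changing the mass by an integral transform in time is a standard transmutation. The multiplier is related to the linear Carleman weights of \cite{BU}. Iterating exponentially small bounds on time averages is in the spirit of \cite{LL}. The minimization argument in Lemma \ref{l32} belongs to the boundary control method \cite{B1,BKLS}, and Lemma \ref{l33} is a quantitative form of Belishev's visualization of waves. The oscillating potentials of Theorem \ref{t4} are inspired by Mandache \cite{Ma}.

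The geometric optics solutions are built in Section 1. Section 2 contains the proof of Theorem \ref{t2}. We prove Theorem \ref{t1} in Section 3 and Theorem \ref{t3} in Section 4. The appendix is devoted to Theorem \ref{t4}.

\section{Geometric optics solutions}

We first fix some notation. Unlabelled norms and inner products are those of $L^2$. Constants are uniform for $\norm q_{L^\infty}\leq M$. The operator $H=-\Delta+q$ is self-adjoint, its spectrum lies in $[-M,\infty)$, and its form domain is $H^1(\M)$. We set
\[\Co(t)=\cos(t\sqrt H),\qquad\Si(t)=\frac{\sin(t\sqrt H)}{\sqrt H},\]
which are entire functions of $H$. For bounded $t$, the operator $\Co(t)$ is bounded on $L^2$, and $\Si(t)$ is bounded from $L^2$ to $H^1$. Moreover
\begin{equation}\label{duh}
u_q^F(t)=\int_0^t\Si(t-t')F(t')\,dt',\qquad\norm{u_q^F(t)}_{H^1}+\norm{\partial_tu_q^F(t)}\leq C\norm F.
\end{equation}

Let $x_0\in\M^T$. The cut locus of $x_0$ has empty interior, so we can choose $p\in\Oo$ outside it with $0<z_0:=d(p,x_0)<T$. Then $x_0$ is not in the cut locus of $p$. Write $x_0=\exp_p(z_0y_0)$ along the minimizing geodesic. We can find $b,r>0$ and a neighborhood $Y$ of $y_0$ in the unit sphere of $T_p\M$ such that
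\[\overline{B(p,r)}\subset\Oo,\qquad r<z_0-3b,\qquad z_0+3b<T,\]
and such that $(z,y)\mapsto\exp_p(zy)$ defines coordinates near $(0,z_0+3b]\times\overline Y$, in which $d(p,\cdot)=z$. In these coordinates $dV=J(z,y)\,dz\,dy$. We put $Q=(z_0-b,z_0+b)\times Y$.

For $\psi\in\mathcal C_0^\infty(Q)$, define
\[a_\psi(t,z,y)=J(z,y)^{-\frac12}\,(J^{\frac12}\psi)(z-t+T,y),\qquad 0\leq t\leq T,\]
so that $a_\psi(T)=\psi$. Fix a smooth function $\zeta(z)$ equal to $0$ for $z\leq r/2$ and to $1$ for $z\geq3r/4$. The next lemma adapts the construction of \cite{RS,Ki}.

\begin{lemma}\label{l11}
For $\psi\in\mathcal C_0^\infty(Q)$ and $\rho\geq1$, there is a source $F_{\psi,\rho}\in L^2((0,T)\times\Oo)$, independent of $q$, such that $\norm{F_{\psi,\rho}}\leq C\rho\norm\psi_{H^3}$ and, for $0\leq t\leq T$,
\[u_q^{F_{\psi,\rho}}=\zeta e^{i\rho(z-t+T)}a_\psi+\Psi,\qquad\norm{\Psi(t)}\leq\frac C\rho\norm\psi_{H^3}.\]
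\end{lemma}

\begin{proof}
Write $a=a_\psi$. We have $\abs{\nabla z}=1$ and $\Delta z=\partial_zJ/J$. Hence $2\partial_ta+2\partial_za+(\Delta z)a=0$, and
\[(\partial_t^2-\Delta)\big(e^{i\rho(z-t+T)}a\big)=e^{i\rho(z-t+T)}(\partial_t^2-\Delta)a.\]
Take $F_{\psi,\rho}=-[\Delta,\zeta](e^{i\rho(z-t+T)}a)$. It is supported in $B(p,r)$ and satisfies the stated bound. Since $z_0+b<T$, the function $\zeta a$ vanishes near $t=0$. Thus $\Psi$ has zero initial data, and
\[(\partial_t^2+H)\Psi=e^{-i\rho t}G,\qquad G=-\zeta e^{i\rho(z+T)}(\partial_t^2-\Delta+q)a.\]
As $q$ does not depend on $t$, we have $\norm{G(t)}+\norm{\partial_tG(t)}\leq C\norm\psi_{H^3}$. We integrate by parts in Duhamel's formula, using $\Si(0)=0$ and $G(0)=0$. This gives
\[\Psi(t)=\frac1{i\rho}\int_0^te^{-i\rho t'}\big(\Si(t-t')\partial_tG(t')-\Co(t-t')G(t')\big)dt',\]
and the estimate follows.
\end{proof}

\section{Unique continuation up to the light cone}

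In this section $p\in\M$ and $r,T>0$ are arbitrary. We choose $0<r_0\leq r$ such that the injectivity radius exceeds $4r_0$ at every point of the compact set $\mathcal K=\overline{B(p,r+T)}$.

Around a point $x_1\in\mathcal K$ we use polar coordinates $(z,y)$, now normalized by $z=d(x_1,\cdot)-r_0\in[-r_0/2,2r_0]$, with $y\in\mathbb S^{n-1}$. Then $g=dz^2+g_z$ and $dV=J\,dz\,dy$. Let $A(z)\geq0$ be the operator on $L^2(\mathbb S^{n-1},dy)$ associated with the form
\[\mathfrak a(z;v)=\int_{\mathbb S^{n-1}}\abs{\nabla_yv}^2_{g_z}dy.\]
Two real second order operators which are symmetric for $dz\,dy$ and have the same principal symbol differ by a function. We therefore have the splitting
\begin{equation}\label{split}
J^{\frac12}HJ^{-\frac12}=-\partial_z^2+A(z)+V,\qquad\norm V_{L^\infty}\leq C.
\end{equation}
By compactness there is $\kappa>0$, independent of $x_1\in\mathcal K$, such that the derivative $\mathfrak a'$ of $\mathfrak a$ in its first argument satisfies
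\begin{equation}\label{kappa}
\mathfrak a'(z;v)\geq-\kappa\,\mathfrak a(z;v).
\end{equation}

For $\mu\geq1$ we introduce the mass
\[m(s)=\mu^2e^{\kappa s},\]
and we let $\varphi(s,\lambda)$ be the solution of
\[\partial_s^2\varphi+\lambda\varphi=m(s)\varphi,\qquad\varphi(0,\lambda)=0,\quad\partial_s\varphi(0,\lambda)=1.\]

\begin{lemma}\label{l21}
For $0\leq s\leq2r_0$, there are even positive measures $k_s$ and $k_s'$ on $[-s,s]$ such that
\[\varphi(s,\lambda)=\int\cos(t\sqrt\lambda)\,dk_s(t),\qquad\partial_s\varphi(s,\lambda)=\int\cos(t\sqrt\lambda)\,dk'_s(t).\]
Their total masses are at most $e^{C\mu}$, and $\varphi(s,0)\geq\sinh(\mu s)/\mu$.
\end{lemma}

\begin{proof}
Let $\sigma_s$ be one half of the Lebesgue measure on $[-s,s]$. Its cosine transform is $\sin(s\sqrt\lambda)/\sqrt\lambda$. Convolution of even measures corresponds to multiplication of their cosine transforms. So Duhamel's formula for $\varphi$ becomes
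\[k_s=\sigma_s+\int_0^sm(s')\,\sigma_{s-s'}*k_{s'}\,ds'.\]
We solve this by iteration. All terms are even positive measures on $[-s,s]$, and their masses sum to $\varphi(s,0)$. For $k'_s$, we replace $\sigma_s$ and $\sigma_{s-s'}$ on the right hand side by $\frac12(\delta_s+\delta_{-s})$ and $\frac12(\delta_{s-s'}+\delta_{s'-s})$. The bounds follow by comparison, since $\mu^2\leq m(s)\leq e^{2\kappa r_0}\mu^2$.
\end{proof}

We call \emph{average of width $\delta$} an operator $\Pi=\int\Co(t)\,d\pi(t)$, where $\pi$ is an even probability measure on $[-\delta,\delta]$. Averages are self-adjoint and commute with $\Co(t)$. The product of two averages is an average, and the widths add up. For $\abs t\leq1$ and $\lambda\geq-M$ we have $\vert1-\cos(t\sqrt\lambda)\vert\leq C\abs t(1+\abs\lambda)^{1/2}$. Hence, for $\delta\leq1$,
\begin{equation}\label{av}
\norm{\Pi v}\leq C\norm v,\qquad\norm{v-\Pi v}\leq C\delta\norm v_{H^1}.
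\end{equation}
By Lemma \ref{l21}, for $\delta\leq r_0/4$ the operator
\[\Pi_{\mu,\delta}=\Big(\int_0^\delta\varphi(s,0)\,ds\Big)^{-1}\int_0^\delta\varphi(s,H)\,ds\]
is an average of width $\delta$. Its normalizing factor satisfies
\begin{equation}\label{norma}
\int_0^\delta\varphi(s,0)\,ds\geq\frac{\cosh(\mu\delta)-1}{\mu^2}\geq c\,\delta^2e^{\mu\delta/2}.
\end{equation}

The following lemma is the central estimate of the paper.

\begin{lemma}\label{l22}
Let $x_1\in\mathcal K$, $0<\ell\leq r_0$, $0<\delta\leq\min(1,r_0/4)$ and $\mu\geq1$. For $f\in L^2(\M)$, set
\[\eta=\sup_{\abs t\leq\ell+4\delta}\norm{\Co(t)f}_{L^2(B(x_1,r_0))}.\]
Then, with $C$ independent of $x_1$, $\ell$, $\delta$, $\mu$ and $f$,
\[\norm{\Pi_{\mu,\delta}f}_{L^2(B(x_1,r_0+\ell))}\leq C\delta^{-4}\big(e^{C\mu}\eta+e^{-\mu\delta/2}\norm f\big).\]
\end{lemma}

\begin{proof}
Both sides are continuous in $f$, so we may assume that $f\in D(H)$. The function $w(s)=\varphi(s,H)f$ is then locally $H^2$ in $(s,x)$, and it solves
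\begin{equation}\label{w}
\partial_s^2w+Hw=m(s)w,\qquad w(0)=0,\quad\partial_sw(0)=f.
\end{equation}

\emph{Step 1: the observed region.} Lemma \ref{l21} gives
\begin{equation}\label{wobs}
\norm{w(s)}_{L^2(B(x_1,r_0))}+\norm{\partial_sw(s)}_{L^2(B(x_1,r_0))}\leq2e^{C\mu}\eta,\qquad0\leq s\leq\ell+4\delta.
\end{equation}
Take a cutoff $\vartheta(s,x)$ with gradient $O(\delta^{-1})$. We require that $\vartheta=1$ when $s\leq\ell+3\delta$ and $d(x_1,x)\leq r_0-\delta$, and that $\vartheta=0$ when $s\geq\ell+4\delta$ or $d(x_1,x)\geq r_0$. Multiply \eqref{w} by $\vartheta^2\overline w$ and integrate by parts over $s>0$. There is no boundary term, since $w(0)=0$. Using \eqref{wobs}, we get
\begin{equation}\label{cac}
\norm{\vartheta\nabla w}^2\leq C\iint_{\operatorname{supp}\vartheta}\big(\abs{\partial_sw}^2+(\mu^2+\delta^{-2})\abs w^2\big)\leq C\delta^{-2}e^{C\mu}\eta^2.
\end{equation}

Let $\chi(z)$ be smooth, equal to $0$ for $z\leq-2\delta$ and to $1$ for $z\geq-\delta$, with $\vert\chi^{(j)}\vert\leq C\delta^{-j}$ for $j=1,2$. By \eqref{split}, the function $v=\chi J^{1/2}w$ satisfies
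\begin{equation}\label{v}
\partial_s^2v-\partial_z^2v+A(z)v-m(s)v=G-Vv,\qquad G=-J^{\frac12}[\Delta,\chi]w.
\end{equation}
For $-2\delta<\xi\leq\ell+\delta$, consider the triangle
\[D_\xi=\{(s,z):\ s>0,\ z>-2\delta,\ s+z<\xi\}.\]
In these triangles we have $s\leq\ell+3\delta$, so $\vartheta=1$ on the support of $G$. Thus \eqref{wobs} and \eqref{cac} yield
\begin{equation}\label{G}
\norm G_{L^2(D_{\ell+\delta}\times\mathbb S^{n-1})}\leq C\delta^{-2}e^{C\mu}\eta.
\end{equation}

\emph{Step 2: an energy estimate independent of $\mu$.} In this step $\abs\cdot$ and $(\cdot,\cdot)$ refer to $L^2(\mathbb S^{n-1})$. Put
\[X=\partial_s-\partial_z,\qquad\mathcal B=\mathfrak a(z;v)-m(s)\abs v^2.\]
Since $m'=\kappa m$, we have
\begin{align*}
2\Re(\partial_s^2v-\partial_z^2v,Xv)&=(\partial_s+\partial_z)\abs{Xv}^2,\\
2\Re(A(z)v-mv,Xv)&=X\mathcal B+\mathfrak a'(z;v)+\kappa m\abs v^2.
\end{align*}
We add these identities and multiply by $e^{-\kappa s}$. Because $\kappa\mathcal B+\kappa m\abs v^2=\kappa\mathfrak a$, equation \eqref{v} gives
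\begin{multline}\label{id}
(\partial_s+\partial_z)\big(e^{-\kappa s}\abs{Xv}^2\big)+X\big(e^{-\kappa s}\mathcal B\big)+e^{-\kappa s}\big(\kappa\abs{Xv}^2+\kappa\mathfrak a+\mathfrak a'\big)\\=2e^{-\kappa s}\Re(G-Vv,Xv).
\end{multline}
The third term on the left is non-negative by \eqref{kappa}.

We integrate \eqref{id} over $D_\xi$, which is legitimate for $v\in H^2$ by density. The quantity $\mathcal B$ has no sign, but it contributes nothing. Indeed, $X$ is tangent to the side $s+z=\xi$, and $v$ vanishes on the two other sides. Furthermore, $Xv=0$ on $z=-2\delta$, and $Xv=\chi J^{1/2}f$ on $s=0$. Therefore the function
\[E(\xi)=\int_{-2\delta}^\xi\abs{Xv(\xi-z,z)}^2dz\]
satisfies
\[E(\xi)\leq C\norm f^2+C\iint_{D_\xi}\big(\abs G^2+\abs v^2+\abs{Xv}^2\big)\,ds\,dz.\]
The derivative of $z\mapsto v(\xi-z,z)$ is $-Xv$, and this function vanishes at $z=-2\delta$. Hence
\[\int_{-2\delta}^\xi\abs{v(\xi-z,z)}^2dz\leq CE(\xi).\]
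It follows that
\[E(\xi)\leq C\norm f^2+C\iint_{D_{\ell+\delta}}\abs G^2\,ds\,dz+C\int_{-2\delta}^\xi E(\xi')\,d\xi',\]
with constants independent of $\mu$. Gronwall's lemma and \eqref{G} now give
\[\norm v_{L^2(D_{\ell+\delta}\times\mathbb S^{n-1})}\leq C\norm f+C\delta^{-2}e^{C\mu}\eta.\]

\emph{Step 3: conclusion.} The triangle $D_{\ell+\delta}$ contains the rectangle $0<s<\delta$, $0\leq z<\ell$, on which $\chi=1$. Using \eqref{wobs} for the ball $B(x_1,r_0)$, we obtain
\[\norm w_{L^2((0,\delta)\times B(x_1,r_0+\ell))}\leq C\norm f+C\delta^{-2}e^{C\mu}\eta.\]
It remains to integrate $w$ over $s\in(0,\delta)$ and to use \eqref{norma}.
\end{proof}

The radius $r_0$ in Lemma \ref{l22} is fixed, while the loss in time is only $4\delta$. We can therefore reach the light cone in a number of steps that does not depend on $\delta$.

\begin{lemma}\label{l23}
There are $N,\delta^*>0$ with the following property. For $0<\delta<\delta^*$ and $\delta\leq\tau\leq T$, there is an average $\Pi$ of width $\delta$ such that, for all $f\in L^2(\M)$,
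\[\norm{\Pi f}_{L^2(B(p,r+\tau-\delta))}\leq e^{\delta^{-N}}\mathcal N(f)+\delta\norm f.\]
Here $\mathcal N(f)$ is the smaller of the norms of $\Co(\cdot)f$ and $\Si(\cdot)f$ in $L^2((0,\tau)\times B(p,r))$.
\end{lemma}

\begin{proof}
Let $k_0=\lceil T/r_0\rceil$, and set
\[h=\frac\delta{5k_0+1},\qquad\ell=\frac{\tau-h}{k_0}-4h.\]
Then $h\leq\ell\leq r_0$. For $0\leq k\leq k_0$ define
\[R_k=r+k(\ell-h),\qquad\tau_k=\tau-h-k(\ell+4h),\qquad\mu_k=h^{-2(k_0-k+1)}.\]
Notice that $R_{k_0}=r+\tau-\delta$ and $\tau_{k_0}=0$. Fix an even probability density $\beta\in\mathcal C_0^\infty(-1,1)$ and let $\beta_h=h^{-1}\beta(\cdot/h)$. Put
\[f_0=\int\beta_h(t)\Co(t)f\,dt,\qquad f_k=\Pi_{\mu_k,h}f_{k-1},\qquad e_k=\sup_{\abs t\leq\tau_k}\norm{\Co(t)f_k}_{L^2(B(p,R_k))}.\]
Then $\norm{f_k}\leq C\norm f$, and $f_{k_0}=\Pi f$ for an average $\Pi$ of width $(k_0+1)h\leq\delta$. We have $\Co(\cdot)f_0=\beta_h*\Co(\cdot)f=\beta_h'*\Si(\cdot)f$. As $\Co$ is even and $\Si$ is odd, this gives $e_0\leq Ch^{-3/2}\mathcal N(f)$.

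Let $k\geq1$, $\abs t\leq\tau_k$ and $x_1\in\overline{B}$, where $\overline B=\{x:d(p,x)\leq R_{k-1}-r_0\}$. We apply Lemma \ref{l22} to $\Co(t)f_{k-1}$, with $h$ in place of $\delta$. We have $B(x_1,r_0)\subset B(p,R_{k-1})$ and $2\Co(t')\Co(t)=\Co(t+t')+\Co(t-t')$. So the corresponding quantity $\eta$ is at most $e_{k-1}$.

Now let $x_1$ run through an $h$-net of $\overline B$ with at most $Ch^{-n}$ points. By following minimizing geodesics from $p$, we see that the balls $B(x_1,r_0+\ell)$ cover $B(p,R_k)$. Consequently
\[e_k\leq Ch^{-n-4}\big(e^{C\mu_k}e_{k-1}+e^{-\mu_kh/2}\norm f\big).\]
We have $\mu_{k-1}h=\mu_k/h$ and $\mu_kh\geq1/h$. For small $h$, an induction on $k$ then gives
\[e_k\leq\exp(C_kh^{-2k_0})\,\mathcal N(f)+e^{-\mu_kh/4}\norm f,\qquad 1\leq k\leq k_0.\]
The case $k=k_0$ proves the lemma, with $N=2k_0+1$.
\end{proof}

We shall also use the following inequality, valid for $0<\sigma<R\leq r+T$:
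\begin{equation}\label{ann}
\norm v_{L^2(B(p,R)\setminus B(p,R-\sigma))}\leq C\sigma^{\frac1{n+1}}\norm v_{H^1(\M)}.
\end{equation}
To see this, note that the Jacobian of $\exp_p$ is bounded on bounded sets, so the annulus has volume at most $C\sigma$. Then apply H\"older's inequality and the local embedding $H^1\subset L^{2(n+1)/(n-1)}$.

\begin{proof}[Proof of Theorem \ref{t2}]
Take $T=\tau$ and $f=u(0)$. The even part of $u$ in time is $\Co(t)f$, so $\mathcal N(f)$ is bounded by $\epsilon=\norm u_{L^2((-\tau,\tau)\times B(p,r))}$. Estimate \eqref{t2a} follows from Lemma \ref{l23} and \eqref{av}. For small $\epsilon>0$, we get \eqref{t2b} from \eqref{t2a} and \eqref{ann} by choosing $\delta=(\frac12\abs{\log\epsilon})^{-1/N}$. For $\epsilon=0$ we let $\delta\to0$. The remaining case is trivial.
\end{proof}

\section{Stability estimate}

We now prove Theorem \ref{t1}. Fix $x_0\in\M^T$, and let $p$, $z_0$, $b$, $r$ and $Q$ be as in Section 1. Let $N$ and $\delta^*$ be given by Lemma \ref{l23}, with $\delta^*$ decreased so that $2\sqrt{\delta^*}<\min(b,1)$. We write
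\[\epsilon=\norm{L_{q_1}-L_{q_2}},\qquad u_j^F=u_{q_j}^F,\qquad W_jF=u_j^F(T).\]
All sources in this section belong to $L^2((0,T)\times\Oo)$ and are extended by zero.

We begin with the identity of Blagoveshchenskii. The function $I(t,s)=\ip{u_j^F(t)}{u_j^{F'}(s)}$ has zero Cauchy data at $t=0$, and
\[(\partial_t^2-\partial_s^2)I=\ip{F(t)}{L_{q_j}F'(s)}-\ip{L_{q_j}F(t)}{F'(s)}.\]
Hence $I(T,T)$ is one half of the integral of the right hand side over $0<t<T$, $t<s<2T-t$. This gives
\begin{equation}\label{blag}
\abs{\ip{W_1F}{W_1F'}-\ip{W_2F}{W_2F'}}\leq C\epsilon\norm F\norm{F'}.
\end{equation}

\begin{lemma}\label{l31}
Let $0<\delta<\delta^*$, $b\leq\tau\leq T$ and $j\in\{1,2\}$. Let $v\in H^1(\M)$ vanish outside $B(p,r+\tau-\delta)$. Then there is $G\in L^2((T-\tau,T)\times B(p,r))$ such that
\[\norm G\leq e^{\delta^{-N}}\norm v,\qquad\norm{W_jG-v}\leq C\delta\norm v_{H^1}.\]
\end{lemma}

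\begin{proof}
Let $W$ be the restriction of $W_j$ to such sources. By \eqref{duh}, $W^*f$ is the restriction of $\Si(T-\cdot)f$ to $(T-\tau,T)\times B(p,r)$. Lemma \ref{l23} and \eqref{av} give, for all $f\in L^2(\M)$,
\[\abs{\ip fv}\leq\abs{\ip{\Pi f}v}+\abs{\ip f{v-\Pi v}}\leq e^{\delta^{-N}}\norm v\norm{W^*f}+C\delta\norm v_{H^1}\norm f.\]
We apply the Hahn--Banach theorem to the functional $(W^*f,f)\mapsto\ip fv$. We obtain $G$ and $e$, with $\norm G\leq e^{\delta^{-N}}\norm v$ and $\norm e\leq C\delta\norm v_{H^1}$, such that $\ip fv=\ip{W^*f}G+\ip fe$ for all $f$. Thus $v=WG+e$.
\end{proof}

For $0<\delta<\delta^*$, we set
\[\eta=\delta^{\frac1{2n+2}}+\epsilon e^{2\delta^{-N}}.\]

\begin{lemma}\label{l32}
For $h\in\mathcal C_0^\infty(z_0-2b,z_0+2b)$, let $\mathbf h(x)=h(d(p,x))$. Then
\[\abs{\ip{\mathbf hW_1F}{W_1F'}-\ip{\mathbf hW_2F}{W_2F'}}\leq C\eta\norm{h'}_{L^1}\norm F\norm{F'}.\]
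\end{lemma}

\begin{proof}
Let $\abs{R-z_0}\leq2b$, $B=B(p,R)$ and $\tau=R-r$, so that $b\leq\tau\leq T$. Take a Lipschitz cutoff $\chi$, equal to $1$ on $B(p,R-2\sqrt\delta)$ and to $0$ outside $B(p,R-\sqrt\delta)$, with $\abs{\nabla\chi}\leq\delta^{-1/2}$. By \eqref{duh}, $\norm{\chi W_1F}_{H^1}\leq C\delta^{-1/2}\norm F$. We apply Lemma \ref{l31} to $\chi W_1F$ and use \eqref{ann}. This produces $G\in L^2((T-\tau,T)\times B(p,r))$ with
\[\norm G\leq Ce^{\delta^{-N}}\norm F,\qquad\norm{W_1G-\one_BW_1F}\leq C\delta^{\frac1{2n+2}}\norm F.\]
By finite speed of propagation, $W_2G$ vanishes almost everywhere outside $B$. Together with \eqref{blag}, this yields
\begin{align*}
\norm{\one_{\M\setminus B}W_2F}^2&\leq\norm{W_2(F-G)}^2\leq\norm{W_1(F-G)}^2+C\epsilon\norm{F-G}^2\\&\leq\norm{\one_{\M\setminus B}W_1F}^2+C\eta\norm F^2.
\end{align*}
The same inequality holds with the indices exchanged. By \eqref{blag} and polarization, we deduce
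\[\abs{\ip{\one_BW_1F}{W_1F'}-\ip{\one_BW_2F}{W_2F'}}\leq C\eta\norm F\norm{F'}.\]
The lemma follows from the formula $\mathbf h=-\int h'(R)\one_{B(p,R)}\,dR$.
\end{proof}

We now take for $F'$ a geometric optics source. The weight $\mathbf h$ will cancel its oscillation and leave the free profile as a test function.

\begin{lemma}\label{l33}
Assume that $\eta\leq1$, and let $Q'$ be open and relatively compact in $Q$. Then
\[\norm{u_1^F(t)-u_2^F(t)}_{L^2(Q')}\leq C\eta^{\frac1{12}}\norm F,\qquad0\leq t\leq T.\]
\end{lemma}

\begin{proof}
By delaying the source, we reduce to the case $t=T$. Fix $h_0\in\mathcal C_0^\infty(z_0-2b,z_0+2b)$ equal to $1$ on $[z_0-b,z_0+b]$. For $\psi\in\mathcal C_0^\infty(Q)$ and $\rho\geq1$, take $F'=F_{\psi,\rho}$ and $h(z)=e^{i\rho z}h_0(z)$. By Lemma \ref{l11},
\[\abs{\ip{\mathbf hW_jF}{W_jF'}-\ip{W_jF}\psi}\leq C\rho^{-1}\norm F\norm\psi_{H^3},\qquad j=1,2.\]
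Since $\norm{h'}_{L^1}\leq C\rho$ and $\norm{F'}\leq C\rho\norm\psi_{H^3}$, Lemma \ref{l32} gives
\[\abs{\ip{(W_1-W_2)F}\psi}\leq C(\rho^{-1}+\rho^2\eta)\norm F\norm\psi_{H^3}.\]
Choose $\rho=\eta^{-1/3}$, and let $\chi\in\mathcal C_0^\infty(Q)$ be equal to $1$ on $Q'$. The function $\chi(W_1-W_2)F$ has norm at most $C\eta^{1/3}\norm F$ in $H^{-3}$. By \eqref{duh}, its norm in $H^1$ is at most $C\norm F$. We conclude by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $q=q_1-q_2$. By the a priori bound, we may assume that $\epsilon$ is small. If $\epsilon>0$, we choose $\delta=(\frac14\abs{\log\epsilon})^{-1/N}$. Then
\begin{equation}\label{eta}
\eta\leq C\,\Theta(\epsilon)^{\frac1{(2n+2)N}},
\end{equation}
and in particular $\eta\leq1$. If $\epsilon=0$, we let $\delta\to0$ at the end of the argument.

Fix $\psi_0\in\mathcal C_0^\infty(Q)$ with $\psi_0(x_0)\neq0$, and put $a=a_{\psi_0}$. There are $b'\in(0,T)$ and a neighborhood $Q'\Subset Q$ of $x_0$ such that $a$ does not vanish on $[T-b',T]\times\overline{Q'}$. Let $F=F_{\psi_0,\rho}$ and $v=u_1^F-u_2^F$. Then
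\[(\partial_t^2-\Delta+q_1)v=-q\,u_2^F.\]
Fix $\beta\in\mathcal C_0^\infty(T-b',T)$ with integral $1$. For $\psi\in\mathcal C_0^\infty(Q')$, we test this equation against
\[\Phi=e^{-i\rho(z-t+T)}a^{-1}\beta(t)\psi(x).\]
On the one hand, $\zeta=1$ on $Q$, so Lemma \ref{l11} gives
\[\abs{\iint q\,u_2^F\Phi\,dV\,dt-\int q\psi\,dV}\leq C\rho^{-1}\norm\psi.\]
On the other hand, Lemma \ref{l33} and the bound $\norm F\leq C\rho$ give
\[\abs{\iint q\,u_2^F\Phi\,dV\,dt}=\abs{\iint v\,(\partial_t^2-\Delta+q_1)\Phi\,dV\,dt}\leq C\rho^3\eta^{\frac1{12}}\norm\psi_{H^2}.\]
With $\rho=\eta^{-1/48}$, we find
\[\abs{\int q\psi\,dV}\leq C\eta^{\frac1{48}}\norm\psi_{H^2},\qquad\psi\in\mathcal C_0^\infty(Q').\]
The compact set $K$ is covered by finitely many such neighborhoods $Q'$. A partition of unity and \eqref{eta} give \eqref{t1a}.

To prove \eqref{t1b}, we apply \eqref{t1a} on a compact neighborhood of $K$ in $\M^T$. For $x\in K$ and small $\sigma$, take $\psi\geq0$ with integral $1$, supported in $B(x,\sigma)$, and such that $\norm\psi_{H^2}\leq C\sigma^{-2-n/2}$. Then
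\begin{equation}\label{bump}
\abs{q(x)}\leq C\sigma^\alpha+C\sigma^{-2-\frac n2}\Theta(\epsilon)^\theta.
\end{equation}
Optimizing in $\sigma$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t3}}

Let $\gamma=\norm{\Lambda_{q_1}-\Lambda_{q_2}}$. We may assume that $\gamma\leq1$. Extend $q_1$ and $q_2$ by zero to $\M$, and let $\Oo$ be a non-empty bounded open subset of $\M\setminus\overline\Omega$.

\begin{lemma}\label{l41}
We have $\norm{L_{q_1}-L_{q_2}}\leq C\gamma^{1/2}$.
\end{lemma}

\begin{proof}
Let $F,F'\in\mathcal C_0^\infty((0,2T)\times\Oo)$. For $0<\sigma\leq1$, let $F_\sigma$ be the convolution of $F$ in time with $\sigma^{-1}\beta(\cdot/\sigma)$, where $\beta\in\mathcal C_0^\infty(0,1)$ is a probability density. By \eqref{duh},
\begin{equation}\label{moll}
\norm{L_{q_j}(F-F_\sigma)}\leq C\sigma\norm F.
\end{equation}
Set $u=u_{q_1}^{F_\sigma}$. By finite speed of propagation, $u$ is supported in a fixed compact set. Estimate \eqref{duh} applied to $\partial_tF_\sigma$, together with elliptic regularity, shows that its $H^2$ norm in $(t,x)$ is at most $C\sigma^{-1}\norm F$. Hence $\norm u_{H^1(\Sigma)}\leq C\sigma^{-1}\norm F$.

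Let $v$ solve $(\partial_t^2-\Delta+q_2)v=F'$ on $\M$, with zero Cauchy data at $t=2T$. Then $\norm v_{L^2(\Sigma)}\leq C\norm{F'}$. Let $\tilde u$ be the solution in $\Omega$ with potential $q_2$, zero initial data and boundary value $u|_\Sigma$. The difference $\tilde u-u$ vanishes on $\Sigma$ and solves $(\partial_t^2-\Delta+q_2)(\tilde u-u)=(q_1-q_2)u$ in $\Omega$. Green's formula, first on $\M$ and then on $\Omega$, gives
\[\iint F'\,(L_{q_1}-L_{q_2})F_\sigma=-\int_0^{2T}\!\!\int_\Omega(q_1-q_2)uv=-\int_\Sigma v\,(\Lambda_{q_1}-\Lambda_{q_2})(u|_\Sigma).\]
Combining this with \eqref{moll}, we obtain $\norm{L_{q_1}-L_{q_2}}\leq C(\sigma+\gamma/\sigma)$. It remains to optimize in $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Fix $T''\in(T',T)$. In case (a), let $K$ be the closure of $\Omega^{T''}$. We can choose $\Oo$ so that $K\subset\M^T$. Estimate \eqref{t1a} requires only bounded potentials, so it applies to the extensions. By Lemma \ref{l41}, it holds with $\Theta(\gamma)$ on the right hand side. For $x\in\Omega^{T'}$ we then argue as in \eqref{bump}, with $\psi$ supported in $\Omega\cap B(x,\sigma)$. This is possible because $\partial\Omega$ is smooth.

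In case (b), the same argument gives the estimate on each bounded part of $\Omega^{T'}$. One such part covers $\Omega^{T'}$ under the translations that preserve $\Omega$. These translations change neither $\gamma$ nor the bound $M$, so the estimate is uniform on $\Omega^{T'}$.
\end{proof}

\section{Appendix}

Here we prove Theorem \ref{t4}. Denote the points of the cylinder by $(z,y)$. Choose a real function $\chi\in\mathcal C_0^\infty(1,2)$, not identically zero, with $\Vert\chi^{(j)}\Vert_{L^\infty}\leq C^{j+1}j!^2$ for all $j$. Repeated integration by parts gives $c_0>0$ such that
\begin{equation}\label{gev}
\abs{\widehat\chi(\xi)}\leq Ce^{-c_0\abs\xi^{1/2}},\qquad\Im\xi\leq0,
\end{equation}
where $\widehat\chi(\xi)=\int e^{-i\xi z}\chi(z)\,dz$. For large integers $k$, set
\[q_\pm=\pm\chi(z)^2U,\qquad U=c_1k^{-\alpha}\cos(ky_1).\]
If $c_1>0$ is small, then $\norm{q_\pm}_{\mathcal C_b^\alpha}\leq M$ for all $k$. Also $\norm{q_+-q_-}_{L^\infty(K)}=c_2k^{-\alpha}$ with $c_2>0$. Theorem \ref{t4} is therefore a consequence of the next lemma.

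\begin{lemma}
There is $c>0$ such that $\norm{L_{q_+}-L_{q_-}}\leq Ce^{-ck^{1/4}}$ for large $k$.
\end{lemma}

\begin{proof}
For $\lambda=\sigma+i$ with $\sigma\in\R$, let $R_\pm=(-\Delta+q_\pm-\lambda^2)^{-1}$ and $R_0=(-\Delta-\lambda^2)^{-1}$. We have $\norm{R_0}\leq1$. Plancherel's theorem in time, applied to $e^{-t}u$, gives
\[\norm{L_{q_+}-L_{q_-}}\leq e^{2T}\sup_\sigma\norm{\one_\Oo(R_+-R_-)\one_\Oo}.\]
By complex conjugation, it suffices to consider $\sigma\geq0$.

Let $P_l$, $l\in\mathbb Z^{n-1}$, be the projection on the mode $e^{il\cdot y}$. Let $\nu=\nu_l$ be the square root of $\lambda^2-\abs l^2$ with positive imaginary part. Then $\Re\nu\geq0$, $\Im\nu\geq1$ and $\abs\nu^2\geq\abs l$. On this mode $R_0$ has kernel $\frac i{2\nu}e^{i\nu\abs{z-z'}}$. Hence $\chi R_0\one_\Oo P_lf$ is a multiple of $\chi(z)e^{i\nu z}e^{il\cdot y}$, with a coefficient bounded by $C\norm f$.

We introduce the bounded invertible Fourier multiplier
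\[E=e^{c_3w(D_z)},\qquad w(\xi)=\operatorname{sgn}(\xi)\min\big(\abs\xi^{\frac12},k^{\frac14}\big),\qquad c_3=\frac{c_0}8.\]
Since $\abs{w(\xi)-w(\xi')}\leq2\abs{\xi-\xi'}^{1/2}$, estimate \eqref{gev} shows that $E^{-1}\chi E$ is bounded uniformly in $k$. The same is then true of $D=E^{-1}\chi R_0\chi E$, because $E$ commutes with $R_0$. For real $\xi$, estimate \eqref{gev} also gives
\[e^{-c_3w(\xi)}\abs{\widehat\chi(\xi-\nu)}\leq C\exp\Big(-c_3w(\Re\nu)-\frac{c_0}2(\Im\nu)^{\frac12}-\frac{c_0}4\abs{\xi-\Re\nu}^{\frac12}\Big).\]
Therefore $B=E^{-1}\chi R_0\one_\Oo$ satisfies
\[\norm{BP_l}\leq C\exp\big(-c_3\min(k,\abs l)^{\frac14}\big).\]
As $w$ is odd, $B'=\one_\Oo R_0\chi E$ is the transpose of $B$, and it obeys the same bound. The operators $B$, $B'$ and $D$ commute with every $P_l$.

For large $k$ the Born series converge, and their even terms cancel:
\[\one_\Oo(R_+-R_-)\one_\Oo=-2B'ZB,\qquad Z=\sum_{j\text{ odd}}U(DU)^{j-1},\qquad\norm Z\leq C.\]
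Each term of $Z$ shifts $l_1$ by odd multiples of $k$. So $PZP=0$, where $P$ is the projection on the modes with $\abs{l_1}<k/2$. We conclude that
\[\norm{B'ZB}\leq C\big(\norm{B(1-P)}+\norm{B'(1-P)}\big)\leq Ce^{-c_3(k/2)^{1/4}}.\qedhere\]
\end{proof}

\end{document}
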